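\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\e{{\epsilon}}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}[remark]{Lemma}
\newtheorem{cor}[remark]{Corollary}
\newtheorem{proposition}[remark]{Proposition}
\newtheorem{definition}[remark]{Definition}

\begin{document}
\title[The cubic NLS on $S^2\times S^1$]{Well-posedness for the cubic NLS
on $S^2\times S^1$ in all subcritical Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic nonlinear Schr\"odinger equation on the product of a
circle with the two dimensional sphere, or with any Zoll surface. We prove
local well-posedness in $H^s$ for all $s$ above the scaling exponent
$\frac12$. The range previously known was $s>\frac34$. In the defocusing
case the solutions are global for $s>\frac56$, both on these products and
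on three dimensional Zoll manifolds.
\end{abstract}
\maketitle

\section{Introduction}

The cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
iu_t+\Delta u=\pm|u|^2u,\qquad u(0)=u_0
\end{equation}
on a closed three dimensional Riemannian manifold $M$ is a basic model for
nonlinear waves which cannot escape to infinity. Its flow preserves the
$L^2$ norm and the energy
\[
\int_M|\nabla u|^2\pm\frac12|u|^4\,dx .
\]
The plus sign is the defocusing one.

In $\R^3$ the symmetry $u(t,x)\to\lambda u(\lambda^2t,\lambda x)$ singles
out the space $\dot H^{\frac12}$. Data concentrated near a point of $M$
behave for a short time as they do in $\R^3$, so $s=\frac12$ is a barrier
for the $H^s$ theory on every manifold. How close one can get to it depends
on the geometry. For general $M$, Burq, G\'erard and Tzvetkov~\cite{BGT1}
proved local well-posedness for $s>1$. The whole range $s>\frac12$ is
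reached on tori, by Bourgain~\cite{B} and Bourgain-Demeter~\cite{BD}, and
on the sphere $S^3$, see \cite{BGT3}.

Scaling does not always give the right answer. On $S^2$ it predicts the
threshold $s=0$, but uniform well-posedness holds for $s>\frac14$ and
fails for $s<\frac14$, see \cite{BGT2}. The reason is that spherical
harmonics can concentrate along a great circle.

The same harmonics are present on $S^2\times S^1$. There Burq, G\'erard and
Tzvetkov~\cite{BGT3} obtained local well-posedness for $s>\frac34$, and as
far as we know this has remained the best result. Half a derivative comes
from counting resonant frequencies, and a quarter from the bound for a
product of two spherical harmonics. Each of these steps is sharp when taken
alone. This leaves the question whether the threshold on $S^2\times S^1$
lies above scaling, as it does on $S^2$. We show that it does not.

Recall that a Zoll manifold is a closed manifold all of whose geodesics are
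closed, with the same minimal period.

\begin{theorem}\label{local}
Let $M=Z\times S^1$, where $Z$ is a Zoll surface and $S^1$ is a circle of
any length. Let $s>\frac12$ and $R>0$. Then there is $T>0$ such that
\eqref{nls}, with either sign, has a solution $u\in C([-T,T];H^s)$ whenever
$\|u_0\|_{H^s}<R$. The solution is unique in the space $X^s$ defined below,
it is a Lipschitz and real analytic function of $u_0$, and it retains any
additional Sobolev regularity of $u_0$.
\end{theorem}

Our second result concerns the long time behavior of solutions with
infinite energy.

\begin{theorem}\label{global}
Let $M$ be as in Theorem~\ref{local}, or a three dimensional Zoll manifold.
Let $\frac56<s<1$. Then the defocusing equation \eqref{nls} is globally
well-posed in $H^s$, and
\[
\|u(t)\|_{H^s}\le C(s,\|u_0\|_{H^s})\,(1+|t|)^{C(s)} .
\]
\end{theorem}

The closest earlier work is that of Chen-Song-Zheng~\cite{CSZ}. They prove
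global well-posedness for $s>\frac{1+3\sqrt5}{8}\approx0.96$ on
$S^2\times S^1$, and for $s>\frac{\sqrt{21}-1}{4}\approx0.90$ on Zoll
manifolds. The exponent $\frac56$ was obtained on flat products by
Zhao-Zheng~\cite{ZZ}. For the quintic equation on $S^2\times S^1$ see
Herr-Strunk~\cite{HS}, and for other products of spheres and tori see
Zhang~\cite{Z}.

\begin{remark}
The range in Theorem~\ref{local} is optimal up to the endpoint, since for
$s<\frac12$ the flow map cannot be $C^3$ at the origin; see
Remark~\ref{sharp}. We do not settle the case $s=\frac12$, and we do not
expect the exponent $\frac56$ in Theorem~\ref{global} to be optimal.
\end{remark}

For dyadic $\lambda\ge1$ let $P_\lambda$ be the spectral projector of
$(1-\Delta)^{\frac12}$ on $[\lambda,2\lambda)$, and write
$u_\lambda=P_\lambda u$. Throughout, $\e>0$ is arbitrarily small. Implicit
constants may depend on $M$, on $\e$ and on the Sobolev exponents. The main
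step in the paper is the following bilinear estimate.

\begin{proposition}\label{pbil}
Let $M$ be as in Theorem~\ref{local}. Then
\begin{equation}\label{bil}
\|e^{it\Delta}f\;e^{it\Delta}g_\mu\|_{L^2([0,1]\times M)}
\lesssim\mu^{\frac12+\e}\|f\|_{L^2}\|g_\mu\|_{L^2}.
\end{equation}
\end{proposition}

The point is that the two losses in \cite{BGT3} cannot occur together. On
any surface, a product of eigenfunctions with frequencies $\lambda$ and
$\mu$ can be large only near the frequencies $|\lambda\pm\mu|$. This acts
as an approximate conservation of momentum, and it reduces the number of
resonances which have to be counted.

On three dimensional Zoll manifolds \eqref{bil} is known, see
Remark~\ref{zoll3}. The rest of the argument applies to every $M$ on which
\eqref{bil} holds. Given a dyadic $N\ge1$ we set
\[
w(\lambda)=\begin{cases}\lambda,&\lambda\le N,\\
N^{1-s}\lambda^s,&\lambda\ge N,\end{cases}
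\qquad
\|f\|_{H^s_N}^2=\sum_\lambda w(\lambda)^2\|f_\lambda\|_{L^2}^2 .
\]
This is the norm used in the $I$-method of \cite{CKSTT}. On a time interval
$J$ it comes with a space $X^s_N(J)$ for solutions and a space $Y^s_N(J)$
for forcing terms. When $N=1$ we drop the subscript. The spaces are related
by

\begin{proposition}\label{plin}
For $t_0\in J$ we have
\[
\|u\|_{X^s_N(J)}\lesssim\|u(t_0)\|_{H^s_N}+\|iu_t+\Delta u\|_{Y^s_N(J)} .
\]
\end{proposition}

The bilinear estimate controls the cubic term:

\begin{proposition}\label{pcub}
Assume \eqref{bil} and let $r\ge s>\frac12$. There is $\theta>0$ such that
for $|J|\le1$
\[
\|u_1\bar u_2u_3\|_{Y^r(J)}\lesssim|J|^\theta
\sum_{i=1}^3\|u_i\|_{X^r(J)}\prod_{j\ne i}\|u_j\|_{X^s(J)} .
\]
\end{proposition}

For the global result we also need the $H^s_N$ norm to grow slowly:

\begin{proposition}\label{pen}
Assume \eqref{bil}. Let $\frac56<s<1$, let $N$ be large and
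$1\le K\le N^{\frac16}$. Let $u$ be a global smooth solution of the
defocusing equation with $\|u(t)\|_{H^s_N}\le K$ for $0\le t\le T$. Then
for these $t$
\[
\|u(t)\|_{H^s_N}^2\lesssim 1+\|u_0\|_{H^s_N}^2+\|u_0\|_{L^4}^4
+(1+T)K^5N^{-\frac12+\e}.
\]
\end{proposition}

Section~\ref{sspaces} contains the definition of the spaces and the proof
of Proposition~\ref{plin}. Products of eigenfunctions are studied in
Section~\ref{sprod}, and Proposition~\ref{pbil} is derived from this in
Section~\ref{sbil}. In Section~\ref{scub} we prove Proposition~\ref{pcub},
along with space-time bounds on long intervals. These are used in
Section~\ref{sen}, where Proposition~\ref{pen} is obtained from an energy
which compares the solution with its time translates.

We first deduce the theorems from the propositions. By
Propositions~\ref{plin} and \ref{pcub}, the Duhamel map is a contraction on
a ball of radius $CR$ in $X^s\cap C([-T,T];H^s)$ if $T^\theta R^2\ll1$. The
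map is a bounded polynomial, so its fixed point is Lipschitz and analytic
in $u_0$. The same estimate on short subintervals gives uniqueness in
$X^s$. If $u_0\in H^r$, then the iterates are bounded in $X^r$ for a time
which depends only on $r$ and on the $H^s$ norm, so regularity persists.
This proves Theorem~\ref{local}, for every $M$ satisfying \eqref{bil}.

In the defocusing case it follows from the case $s=1$ and the conservation
laws that smooth data have global smooth solutions. Consider one with
$\|u_0\|_{H^s}<R$, and fix $T>0$. Choose $\gamma$ and $\e$ with
\[
1-s<\gamma,\qquad 3\gamma+\e<\frac12,
\]
and let $K=N^\gamma$. We have $\|u_0\|_{H^s_N}\lesssim N^{1-s}R$ and
$\|u_0\|_{L^4}\lesssim R$. Suppose that $\|u(t)\|_{H^s_N}\le K$ on some
interval $[0,T']\subset[0,T]$. On this interval Proposition~\ref{pen} gives
\[
\|u(t)\|_{H^s_N}^2\le C(R)N^{2-2s}+C(1+T)N^{3\gamma+\e-\frac12}K^2
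\le\frac14K^2,
\]
provided that $N\ge C(s,R)(1+T)^{C(s)}$. By continuity the bound holds on
all of $[0,T]$, and hence $\|u(t)\|_{H^s}\lesssim K$ there. Approximation
by smooth data, the local theory and time reversal now yield
Theorem~\ref{global}.

\section{The function spaces}\label{sspaces}

We start with a heuristic account of the time scales, which is not used in
the proofs. A solution of size $K$ in $H^1$ is described by the linear flow
for a time $K^{-4}$. Its high frequencies do better. They travel quickly
along geodesics, so they only feel the average of the potential $|u|^2$
over a geodesic, and this is at most about $K^2$. They should therefore
stay close to free waves for a time $K^{-2}$.

We will accordingly measure each frequency on its own time scale. Frequency
dependent intervals appear in \cite{BGT1}, and are combined with almost
conserved energies by Christ-Colliander-Tao~\cite{CCT} and
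Koch-Tataru~\cite{KT}. Here the intervals get longer as the frequency
increases, as in the long time Strichartz estimates of Dodson~\cite{D}. We
use the space $V^2$ of \cite{KT}; see also Hadac-Herr-Koch~\cite{HHK}.

\begin{definition}
Let $J$ be a compact interval. Then $V^2(J)$ consists of the right
continuous functions $u:J\to L^2(M)$ with finite norm
\begin{multline*}
\|u\|_{V^2(J)}=\sup_{t\in J}\|u(t)\|_{L^2}\\
+\sup_{t_0<\dots<t_n}\Big(\sum_j
\|e^{-it_{j+1}\Delta}u(t_{j+1})-e^{-it_j\Delta}u(t_j)\|_{L^2}^2
\Big)^{\frac12}.
\end{multline*}
For $F\in L^1(J;L^2)$ we set
\[
\|F\|_{W(J)}=\sup\Big\{\Big|\int_J\langle F,v\rangle\,dt\Big|:\
\|v\|_{V^2(J)}\le1\Big\}.
\]
\end{definition}

Both norms are invariant under time translations, and bounded functions of
$\Delta$ act boundedly on them. The $W$ norm is subadditive with respect to
partitions of $J$. We define
\[
\|u\|_{X^s_N(J)}^2=\sum_\lambda w(\lambda)^2\|u_\lambda\|_{V^2(J)}^2,\qquad
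\|F\|_{Y^s_N(J)}^2=\sum_\lambda w(\lambda)^2\|F_\lambda\|_{W(J)}^2 .
\]

A step function $\sum_j1_{[t_j,t_{j+1})}e^{it\Delta}g_j$ with
$\sum\|g_j\|_{L^2}^2\le1$ has $V^2$ norm at most $3$. Testing Duhamel's
formula against such functions gives
\begin{equation}\label{duh}
\|u\|_{V^2(J)}\lesssim\|u(t_0)\|_{L^2}+\|iu_t+\Delta u\|_{W(J)},
\end{equation}
and Proposition~\ref{plin} follows.

We also need a standard decomposition, see \cite{HHK}. If
$\|u\|_{V^2(J)}\le1$, then
\begin{equation}\label{steps}
u=\sum_{j\ge0}u^j,\qquad\|u^j\|_{L^\infty L^2}\lesssim2^{-j},
\end{equation}
where $u^j$ is a piecewise free wave with $O(4^j)$ pieces and with the same
spectral localization as $u$. To see this, restart the free evolution each
time its distance to $u$ reaches $2^{-j}$. This happens at most $4^j$
times. The $u^j$ are the differences of consecutive approximations.

Finally, we will use the Bernstein inequalities
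\[
\|\nabla^kP_{\le\lambda}f\|_{L^p}\lesssim
\lambda^{k+\frac32-\frac3p}\|P_{\le\lambda}f\|_{L^2},\qquad 2\le p\le\infty,
\]
and their duals. They follow from elliptic regularity and the
Gagliardo-Nirenberg inequality.

\section{Products of eigenfunctions}\label{sprod}

In this section $\Sigma$ is an arbitrary closed surface, with distance
$d=d(x,y)$, and $D=\sqrt{-\Delta_\Sigma}$. The spectrum of a function is
always understood with respect to $D$. Given $\lambda,\mu\ge1$, not
necessarily dyadic, and $L\ge0$, we denote by $\Pi_L$ the spectral
projector of $D$ on the set of points at distance at least $L$ from both
$\lambda+\mu$ and $|\lambda-\mu|$. In particular $\Pi_0$ is the identity.

\begin{proposition}\label{pprod}
Let $f$ and $g$ have spectrum in $[\lambda-R,\lambda+R]$, respectively
$[\mu-R,\mu+R]$. Then
\begin{equation}\label{prod}
\|\Pi_L(fg)\|_{L^2}^2\le C(\Sigma,R)\,\frac{\min\{\lambda,\mu\}}{1+L}\,
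\|f\|_{L^2}^2\|g\|_{L^2}^2 .
\end{equation}
\end{proposition}

For the full product the sharp constant is $\min\{\lambda,\mu\}^{\frac12}$,
by \cite{BGT2}. Thus \eqref{prod} is an improvement as soon as
$L\gg\min\{\lambda,\mu\}^{\frac12}$. Our proof analyzes the pointwise
product of two spectral kernels. On $S^2$ this is the object described by
the classical linearization formula for Legendre polynomials.

Fix $\delta>0$ small, depending on $\Sigma$. Let $\chi\ge0$ be an even
Schwartz function with $\chi\ge1$ on $[-R,R]$ and with $\hat\chi$ supported
in $(-\delta,\delta)$. Let $G_\lambda(x,y)$ be the kernel of
\[
\chi(\lambda-D)+\chi(\lambda+D)
=\frac1\pi\int\hat\chi(t)e^{it\lambda}\cos(tD)\,dt .
\]
We use two classical facts, for which we refer to Sogge~\cite{S1,S2}.

\begin{lemma}\label{lkernel}
For $\lambda\ge1$ and $x\ne y$ we have
$G_\lambda=\sum_\pm e^{\pm i\lambda d}a_\lambda^\pm$, where the amplitudes
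are supported in $\{d\le2\delta\}$ and
\[
|\nabla_{x,y}^ka^\pm_\lambda|\le C_k\,\lambda(1+\lambda d)^{-\frac12}d^{-k}.
\]
\end{lemma}

\begin{proof}
By finite speed of propagation $G_\lambda$ vanishes for $d>\delta$. In the
region $d\le2\delta$ the Hadamard parametrix for $\cos(tD)$ gives
\[
G_\lambda(x,y)=\int_0^\infty J_0(\xi d)\,b_\lambda(x,y,\xi)\,\xi\,d\xi
+r_\lambda(x,y).
\]
Here $b_\lambda$ and its $(x,y)$ derivatives are
$O((1+|\xi-\lambda|)^{-m})$ for every $m$, while $r_\lambda$ and its
derivatives are $O(\lambda^{-m})$. The Bessel function can be written as
$J_0(t)=\sum_\pm e^{\pm it}j_\pm(t)$ with
$|j_\pm^{(k)}(t)|\lesssim t^{-k}(1+t)^{-\frac12}$ for $t>0$. Since
$|\nabla^kd|\lesssim d^{1-k}$, the functions
\[
\int_0^\infty e^{\pm i(\xi-\lambda)d}j_\pm(\xi d)\,b_\lambda\,\xi\,d\xi,
\qquad e^{-i\lambda d}r_\lambda
\]
obey the stated bounds. It remains to multiply them by a cutoff in $d$.
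\end{proof}

\begin{lemma}\label{losc}
Let $r\le4\delta$ and $\nu\in\R$. Let $b$ be supported in
$\{r/2\le d\le2r\}$, with $|\nabla_{x,y}^kb|\le C_kr^{-k}$. Then the
operator with kernel $e^{i\nu d}b$ has norm
$O(r^2(1+|\nu|r)^{-\frac12})$ on $L^2(\Sigma)$.
\end{lemma}

\begin{proof}
Schur's test gives the bound $r^2$, so we assume $|\nu|r\ge1$. By a
partition of unity with bounded overlap we may confine $x$ and $y$ to two
balls of radius $cr$, with $c$ small. Take normal coordinates in which both
centers lie on the first axis, and rescale by $r$. The phase becomes
$\nu r\varphi$, where $\varphi$ is bounded in $C^\infty$ and close to
$|x-y|$. Hence $|\partial_{x_2}\partial_{y_2}\varphi|\gtrsim1$. For fixed
$x_1,y_1$, H\"ormander's $L^2$ bound for nondegenerate oscillatory
integrals \cite[Theorem 2.1.1]{S1} gives the factor
$(|\nu|r)^{-\frac12}$. We then integrate in $x_1,y_1$ and scale back.
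\end{proof}

\begin{proof}[Proof of Proposition~\ref{pprod}]
We may assume that $\mu\le\lambda$. Let $\mathcal T$ be the operator with
kernel $G_\lambda(x,y)G_\mu(x,y)$. Let $(e_i)$ be a real orthonormal basis
with $De_i=\ell_ie_i$, and put
$\chi_\lambda(\ell)=\chi(\lambda-\ell)+\chi(\lambda+\ell)$. Then
\[
\langle\mathcal Th,h\rangle=\sum_{i,j}\chi_\lambda(\ell_i)\chi_\mu(\ell_j)
|\langle e_ie_j,h\rangle|^2 .
\]
All the weights are nonnegative, and they are at least $1$ on the spectra
of $f$ and $g$. Expanding $f$ and $g$ and using Cauchy-Schwarz we find
\[
|\langle fg,h\rangle|^2\le\|f\|_{L^2}^2\|g\|_{L^2}^2\,
\langle\mathcal Th,h\rangle .
\]
We apply this with $h=\Pi_Lh$. It is then enough to show that
\begin{equation}\label{TT}
\|\Pi_L\mathcal T\|\lesssim\frac{\mu}{1+L}.
\end{equation}

By Lemma~\ref{lkernel} and a dyadic partition in $d$, the operator
$\mathcal T$ is a sum of operators $\mathcal T_{\nu,r}$, where
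$\nu=\pm\lambda\pm\mu$ and $r\le4\delta$ is dyadic. Their kernels have the
form
\[
\frac{\lambda\mu}{(1+\lambda r)^{\frac12}(1+\mu r)^{\frac12}}\,e^{i\nu d}b,
\]
with $b$ as in Lemma~\ref{losc}. For every choice of signs
$\lambda\le|\nu|+\mu$, and so $1+\lambda r\le(1+|\nu|r)(1+\mu r)$.
Therefore Lemma~\ref{losc} gives
\begin{equation}\label{Tr}
\|\mathcal T_{\nu,r}\|\lesssim\frac{\lambda\mu r^2}{1+\lambda r}\le\mu r .
\end{equation}

{\bf Case 1.} $Lr\le1$. The bounds \eqref{Tr} for these $r$ add up to
$O(\mu/(1+L))$.

{\bf Case 2.} $Lr>1$, which forces $L\ge1$. Since $|\nabla_xd|=1$, we have
\[
(\Delta_x+\nu^2)(e^{i\nu d}b)=e^{i\nu d}
\big(2i\nu\nabla_xd\cdot\nabla_xb+i\nu b\,\Delta_xd+\Delta_xb\big).
\]
The new amplitude is $r^{-1}(|\nu|+r^{-1})$ times an amplitude of the same
type as $b$. Using this twice, together with $r^{-1}<L$, we obtain as in
\eqref{Tr}
\[
\|(D^2-\nu^2)^2\mathcal T_{\nu,r}\|\lesssim
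\Big(\frac{|\nu|+L}{r}\Big)^2\mu r .
\]
If $\ell\ge0$ and $|\ell-|\nu||\ge L$, then
$|\ell^2-\nu^2|\ge L\max\{L,|\nu|\}$. Hence
\[
\|\Pi_L\mathcal T_{\nu,r}\|\lesssim\frac{\mu r}{(Lr)^2}.
\]
The sum over $r>L^{-1}$ is $O(\mu/L)$, and \eqref{TT} follows.
\end{proof}

\section{The bilinear estimates}\label{sbil}

We now prove Proposition~\ref{pbil} by reducing it to an estimate on the
two dimensional torus. A reduction from Zoll manifolds to the one
dimensional torus was used for linear estimates by
Huang-Sogge~\cite{HuS}.

After rescaling the metric, the geodesics of $Z$ have period $2\pi$ and
$\Delta=\Delta_Z+\kappa\partial_z^2$, where $z\in\T=\R/2\pi\mathbb Z$ and
$\kappa>0$. We need two known results. The first is the clustering of the
spectrum \cite{W,CdV}, in the form used in \cite{BGT2}. There are an
integer $\alpha\ge0$ and a constant $R$ such that every eigenvalue of
$-\Delta_Z$ is within $R$ of one of the numbers
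\[
\rho_n^2,\qquad\rho_n=n+\frac\alpha4,\quad n\ge1 .
\]
Assigning each eigenvalue to one such $n$, we get an orthogonal
decomposition $L^2(Z)=\bigoplus H_n$. Functions in $H_n$ have spectrum in
$[\rho_n-R,\rho_n+R]$.

The second is the Strichartz estimate of Bourgain-Demeter~\cite{BD}, which
for rational $\kappa$ goes back to \cite{B}. If $Q$ is a square of side
$O(\mu)$ and $I$ is a unit interval, then
\begin{equation}\label{torus}
\Big\|\sum_{(n,k)\in Q}c_{n,k}e^{i(ny+kz)-it(n^2+\kappa k^2)}
\Big\|_{L^4(I\times\T^2)}\lesssim\mu^\e\|c\|_{l^2}.
\end{equation}
By Galilean invariance the position of $Q$ plays no role. For the same
reason we may replace $n^2$ by $\rho_n^2$, and by reflection we may replace
$y$ by $-y$.

\begin{proof}[Proof of Proposition~\ref{pbil}]
Let $A$ be the operator equal to $\rho_n^2+\kappa k^2$ on
$H_n\otimes e^{ikz}$. Then $\Delta+A$ is bounded and commutes with $A$ and
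$\Delta$. Expanding $e^{it(\Delta+A)}$ in a power series, we see that it
suffices to prove \eqref{bil} for $e^{-itA}$.

We may assume that $f$ and $g=g_\mu$ are finite sums of norm one,
\[
f=\sum f_{n,k}e^{ikz},\qquad g=\sum g_{m,l}e^{ilz},
\]
with $f_{n,k}\in H_n$, $g_{m,l}\in H_m$ and $m,|l|\lesssim\mu$. Let
$a_{n,k}$ and $b_{m,l}$ be the $L^2(Z)$ norms of the coefficients. For
$p=(n,k,m,l)$ we write
\[
F_p=f_{n,k}\,g_{m,l},\qquad c_p=a_{n,k}b_{m,l},\qquad
\omega_p=\rho_n^2+\rho_m^2+\kappa(k^2+l^2).
\]
The product of the two waves is $\sum_pe^{-it\omega_p+i(k+l)z}F_p$.

We split each $F_p$ using the projectors $\Pi_L$ associated with the pair
$(\rho_n,\rho_m)$:
\[
F_p=\Pi_\mu F_p+(\Pi_0-\Pi_1)F_p+\sum_{2\le L\le\mu}(\Pi_{L/2}-\Pi_L)F_p ,
\]
with $L$ dyadic. Apart from the first, each term has spectrum within $L$ of
$\rho_n+\rho_m$ or $|\rho_n-\rho_m|$, where $L=1$ for the second term. We
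split it further into three orthogonal pieces $F_p^{L,\sigma}$, indexed by
$\sigma\in\{(1,1),(1,-1),(-1,1)\}$, so that the spectrum of
$F_p^{L,\sigma}$ is within $L$ of $\sigma_1\rho_n+\sigma_2\rho_m$. Since
$\rho_m\lesssim\mu$, Proposition~\ref{pprod} gives
\begin{equation}\label{pieces}
\|\Pi_\mu F_p\|_{L^2}\lesssim c_p,\qquad
\|F_p^{L,\sigma}\|_{L^2}\lesssim\Big(\frac\mu L\Big)^{\frac12}c_p .
\end{equation}

There are $O(\log 2\mu)$ types of pieces, so we can treat one type at a
time. We denote it by $\tilde F_p$. Choose a Schwartz function $\phi\ge0$
with $\phi\ge1$ on $[0,1]$, such that $\hat\phi$ is nonnegative and
supported in $[-1,1]$. Then
\begin{multline}\label{expand}
\Big\|\sum_pe^{-it\omega_p+i(k+l)z}\tilde F_p\Big\|_{L^2([0,1]\times M)}^2\\
\lesssim\sum_{k+l=k'+l'}\hat\phi(\omega_p-\omega_{p'})
|\langle\tilde F_p,\tilde F_{p'}\rangle| .
\end{multline}
We have to bound the right hand side by $\mu^{1+O(\e)}$.

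{\bf Case 1.} $\tilde F_p=\Pi_\mu F_p$. Here \eqref{pieces} has no loss,
and we count as in \cite{BGT3}. Fix $p$. There are $O(\mu)$ choices of
$l'$, and each determines $k'$. The condition
$|\omega_p-\omega_{p'}|\le1$ then leaves $O(1)$ values for the integer
\[
X=(4\rho_{n'})^2+(4\rho_{m'})^2 .
\]
If $X\le\mu^4$, then by the divisor bound it has $O(\mu^\e)$
representations as a sum of two squares. If $X>\mu^4$, then
$\rho_{m'}\lesssim\mu$ confines $\rho_{n'}$ to an interval of length
$O(\mu^2X^{-\frac12})=O(1)$, and $n'$ determines $m'$. Thus each $p$
interacts with $O(\mu^{1+\e})$ indices $p'$. By Schur's test the sum in
\eqref{expand} is $O(\mu^{1+\e}\sum c_p^2)=O(\mu^{1+\e})$.

{\bf Case 2.} $\tilde F_p=F_p^{L,\sigma}$. The inner product in
\eqref{expand} vanishes unless the two spectra meet, which requires
\[
j=\sigma_1(n-n')+\sigma_2(m-m')\in[-2L,2L].
\]
By \eqref{pieces} the sum in \eqref{expand} is bounded by a multiple of
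\[
\frac\mu L\sum_{|j|\le2L}S_j,\qquad
S_j=\sum\hat\phi(\omega_p-\omega_{p'})c_pc_{p'},
\]
where $S_j$ runs over the pairs with $k+l=k'+l'$ and with the given value
of $j$. We introduce two waves on $\T^2$,
\[
\begin{split}
U&=\sum a_{n,k}e^{i(\sigma_1ny+kz)-it(\rho_n^2+\kappa k^2)},\\
V&=\sum b_{m,l}e^{i(\sigma_2my+lz)-it(\rho_m^2+\kappa l^2)} .
\end{split}
\]
Then
\[
S_j=\frac1{4\pi^2}\int_\R\int_{\T^2}\phi(t)e^{-ijy}|UV|^2\,dy\,dz\,dt
\lesssim\sup_{|I|=1}\|UV\|_{L^2(I\times\T^2)}^2 .
\]
Decompose $U=\sum U_Q$ according to frequency squares of side $\mu$. The
frequencies of $V$ are $O(\mu)$, so the products $U_QV$ are almost
orthogonal in $L^2(\T^2)$. By \eqref{torus},
\[
\|UV\|_{L^2(I\times\T^2)}^2\lesssim
\sum_Q\|U_Q\|_{L^4}^2\|V\|_{L^4}^2\lesssim\mu^{4\e}.
\]
Summing over the $O(L)$ values of $j$ we obtain the bound $\mu^{1+4\e}$.
\end{proof}

\begin{remark}\label{zoll3}
A three dimensional Zoll manifold has the same spectral clustering. By
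\cite{BGT3}, for $f\in H_n$ and $g\in H_m$ with $m\lesssim\mu$ one has
$\|fg\|_{L^2}\lesssim\mu^{\frac12+\e}\|f\|_{L^2}\|g\|_{L^2}$. Together with
the count of Case 1, where now there is no $l'$ to choose, this gives the
known estimate \eqref{bil} on such manifolds.
\end{remark}

\begin{remark}\label{sharp}
The usual concentration example shows that the exponent $\frac12$ cannot be
lowered. By Weyl's law, for large $\mu$ the kernel of $P_\mu$ is
$\gtrsim\mu^3$ at some point $(x_0,x_0)$. Let $f$ be $P_\mu(\cdot,x_0)$,
normalized in $L^2$. By Bernstein's inequality
$|e^{it\Delta}f|\gtrsim\mu^{\frac32}$ for $|t|\le c\mu^{-2}$ and
$d(x,x_0)\le c\mu^{-1}$. Hence
$\|e^{it\Delta}f\|_{L^4([0,T]\times M)}^4\gtrsim\mu$. If the time $T$ flow
map were $C^3$ at the origin of $H^s$, then pairing its third derivative
with $e^{iT\Delta}f$ would bound this quantity by
$\|f\|_{H^s}^3\|f\|_{H^{-s}}\approx\mu^{2s}$.
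\end{remark}

For Theorem~\ref{global} we also use the short time estimate of
Hani~\cite{H}. On every closed three dimensional manifold, for
$\mu\le\lambda$,
\begin{equation}\label{hani}
\|e^{it\Delta}f_\lambda\;e^{it\Delta}g_\mu\|_{L^2([0,\lambda^{-1}]\times M)}
\lesssim\mu\lambda^{-\frac12}\|f_\lambda\|_{L^2}\|g_\mu\|_{L^2}.
\end{equation}
For an interval $J$ with $|J|\le1$ we set
\[
B(\lambda,\mu)=\min\big\{\mu^{\frac12},\ \mu^{\frac32}|J|^{\frac12},\
\mu(|J|+\lambda^{-1})^{\frac12}\big\},
\]
and we note that
\begin{equation}\label{Bprop}
\mu^{\frac32}|J|^{\frac12}\le\mu B(\lambda,\mu),\qquad
B(\lambda',\mu)\le\Big(1+\frac\lambda{\lambda'}\Big)^{\frac12}
B(\lambda,\mu).
\end{equation}

\begin{cor}\label{cbil}
Assume \eqref{bil}. Then for all dyadic $\lambda,\mu$ and $|J|\le1$
\[
\|u_\lambda v_\mu\|_{L^2(J\times M)}\lesssim\mu^\e B(\lambda,\mu)
\|u_\lambda\|_{V^2(J)}\|v_\mu\|_{V^2(J)} .
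\]
\end{cor}

\begin{proof}
We may assume that $\mu\le\lambda$, because otherwise exchanging the
factors gives a better bound. For free waves the three terms in $B$ come
from \eqref{bil}, from Bernstein's inequality, and from \eqref{hani}
applied on $O(1+\lambda|J|)$ intervals. In general we normalize both
factors and decompose them as in \eqref{steps}. Square summing over all
pairs of pieces gives
$\|u^jv^k\|_{L^2}\lesssim\mu^{\frac\e2}B(\lambda,\mu)$. Bernstein's
inequality and \eqref{Bprop} give
$\|u^jv^k\|_{L^2}\lesssim2^{-j-k}\mu B(\lambda,\mu)$. The sum over $j$ and
$k$ therefore costs only a factor $\log^22\mu$.
\end{proof}

\section{The cubic term}\label{scub}

From here on $M$ is any closed three dimensional manifold satisfying
\eqref{bil}. We begin with a single dyadic interaction.

\begin{lemma}\label{lcub}
Let $|J|\le1$ and $m>0$. Let $v_j=P_{\lambda_j}v_j$, where
$\lambda_1\ge\lambda_2,\lambda_3$ and $\|v_j\|_{V^2(J)}\le1$. Then
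\[
\|P_\lambda(v_1v_2v_3)\|_{W(J)}\lesssim_m
\min\Big\{1,\frac{\lambda_1}\lambda\Big\}^m
(\lambda_2\lambda_3)^\e B(\lambda,\lambda_2)B(\lambda,\lambda_3).
\]
The same holds if any of the factors are conjugated.
\end{lemma}

\begin{proof}
Let $\|v\|_{V^2(J)}\le1$, and denote by $S$ the integral of
$v_1v_2v_3\overline{P_\lambda v}$ over $J\times M$. Write
$\beta=B(\lambda,\lambda_2)B(\lambda,\lambda_3)$. We apply
Corollary~\ref{cbil} to $v_2P_\lambda v$ and to $v_1v_3$. By \eqref{Bprop},
\[
|S|\lesssim\Big(1+\frac\lambda{\lambda_1}\Big)^{\frac12}
(\lambda_2\lambda_3)^{\frac\e2}\beta .
\]
This suffices if $\lambda\le\lambda_1$. Otherwise we also use that, by the
Leibniz rule and Bernstein's inequality,
$\|v_1v_2v_3\|_{H^k}\lesssim\lambda_1^k(\lambda_2\lambda_3)^{\frac32}$ for
every integer $k\ge0$. Hence
\[
|S|\lesssim\Big(\frac{\lambda_1}\lambda\Big)^k
|J|(\lambda_2\lambda_3)^{\frac32}
\le\Big(\frac{\lambda_1}\lambda\Big)^k\lambda_2\lambda_3\,\beta .
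\]
We take the geometric mean of the two bounds, with weight $\frac\e2$ on the
second, and choose $k\ge2(m+1)/\e$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pcub}]
Since $H^s\subset L^3$, the product can be expanded into dyadic pieces.
Choose $\e,\theta\in(0,1)$ with $\e+\theta<s-\frac12$. Then
\[
\sum_\mu\mu^{\e-s}B(\lambda,\mu)\le
\sum_\mu\mu^{\e-s+\frac12}\big(\mu|J|^{\frac12}\big)^\theta
\lesssim|J|^{\frac\theta2},
\]
which takes care of the two lower frequencies in Lemma~\ref{lcub}. For the
highest one we take $m>r$. The matrix
$(\lambda/\lambda_1)^r\min\{1,\lambda_1/\lambda\}^m$ is then bounded on
$l^2$, and the conclusion follows.
\end{proof}

In the rest of the paper $u$, $N$, $K$ and $T$ are as in
Proposition~\ref{pen}. We set
\[
c_\lambda=\frac K{w(\lambda)},\qquad\lambda_*=\min\{\lambda,N\},\qquad
\lambda^*=\max\{\lambda,N\},
\]
and $I_0=[0,T+N^{-1}]$. The next lemma makes precise the time scales
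discussed in Section~\ref{sspaces}.

\begin{lemma}\label{ltime}
a) If $J\subset I_0$ and $|J|\le N^{-1}$, then
$\|u\|_{X^s_N(J)}\lesssim K$.

b) If $I\subset I_0$ and $|I|\le\lambda_*N^{-1}K^{-2}$, then
$\|u_\lambda\|_{V^2(I)}\lesssim N^{2\e}c_\lambda$.
\end{lemma}

\begin{proof}
a) It is enough to consider $J=[t_0,t_0+2N^{-1}]$ with $t_0\in[0,T]$. We
use the second term in $B$ for $\mu\le N^{\frac12}$ and the first for
larger $\mu$. This gives
\[
\sum_\mu\mu^\e B(\lambda,\mu)\,w(\mu)^{-1}\lesssim N^{-\frac14+\e}.
\]
The matrix $w(\lambda)w(\lambda_1)^{-1}\min\{1,\lambda_1/\lambda\}^2$ is
bounded on $l^2$, uniformly in $N$. So by Lemma~\ref{lcub} the trilinear
map from $X^s_N(J)^3$ to $Y^s_N(J)$ has norm $O(N^{-\frac12+2\e})$. Since
$K^2N^{-\frac12+2\e}\ll1$, the Duhamel map is a contraction on a ball of
radius $CK$ in $X^s_N(J)$. By uniqueness its fixed point is $u$.

b) Let $J$ be as in (a). Now we use the third term in $B$ for $\mu\le N$
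and the first for $\mu>N$, and obtain
\begin{equation}\label{gamma}
\sum_\mu\mu^\e B(\lambda,\mu)\,c_\mu\lesssim N^\e K\lambda_*^{-\frac12}.
\end{equation}
By (a) and Lemma~\ref{lcub} with $m=2$ it follows that
\[
\|P_\lambda(|u|^2u)\|_{W(J)}\lesssim N^{2\e}K^2\lambda_*^{-1}c_\lambda .
\]
If $|I|\le N^{-1}$ then (b) is contained in (a). Otherwise $I$ is a union
of $O(\lambda_*K^{-2})$ such intervals $J$. We add up their contributions
and apply \eqref{duh}.
\end{proof}

This leads to bounds on the whole time interval.

\begin{cor}\label{cst}
For $0\le a,b\le N^{-2}$ we have
\begin{equation}\label{L4}
\|u_\lambda\|_{L^4(I_0\times M)}\lesssim
(1+T)^{\frac14}K^{\frac12}(\lambda^*)^{\frac14+3\e}c_\lambda
\end{equation}
and
\begin{equation}\label{L2}
\|u(t+a)\,u_\lambda(t+b)\|_{L^2([0,T]\times M)}\lesssim
(1+T)^{\frac12}N^\e K\Big(\frac N{\lambda_*}\Big)^{\frac12}c_\lambda .
\end{equation}
Both bounds also hold with $\lambda^{-2}\Delta u_\lambda$ in place of
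$u_\lambda$.
\end{cor}

\begin{proof}
On each interval $I$ as in Lemma~\ref{ltime}(b), Corollary~\ref{cbil} gives
$\|u_\lambda\|_{L^4}^4\lesssim\lambda^{1+2\e}N^{8\e}c_\lambda^4$. We need
$O((1+T)NK^2\lambda_*^{-1})$ of them to cover $I_0$, and
$\lambda N/\lambda_*=\lambda^*$. This proves \eqref{L4}. For \eqref{L2} we
use Lemma~\ref{ltime}(a), Corollary~\ref{cbil} and \eqref{gamma} on
$O((1+T)N)$ intervals of length at most $N^{-1}$. The last assertion holds
because only the $V^2$ norms of $u_\lambda$ were used.
\end{proof}

\section{The modified energy}\label{sen}

We turn to the proof of Proposition~\ref{pen}. The $I$-method inserts a
spectral multiplier into the energy, and on a manifold the resulting
commutators are awkward. We cut off the high frequencies with a difference
quotient in time instead. Energies built from time derivatives were used to
study high Sobolev norms by Planchon-Tzvetkov-Visciglia~\cite{PTV}.

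For $0<h\le N^{-2}$ we write $u^h(t)=u(t+h)$ and define
\[
E_h(t)=\frac1h\,\Im\int_Mu\,\overline{u^h}\,dx
-\frac1{2h}\int_t^{t+h}\|u(t')\|_{L^4}^4\,dt' .
\]
Both $u$ and $u^h$ solve the defocusing equation, so
\[
\frac d{dt}\,\Im\int_Mu\,\overline{u^h}\,dx
=\int_M(|u^h|^2-|u|^2)\,\Re(u\,\overline{u^h})\,dx .
\]
We substitute $2\Re(u\,\overline{u^h})=|u^h|^2+|u|^2-|u^h-u|^2$. The first
two terms cancel the derivative of the last term in $E_h$, and we are left
with
\begin{equation}\label{ident}
\frac d{dt}E_h=-\frac1{2h}\int_M(|u^h|^2-|u|^2)\,|u^h-u|^2\,dx .
\end{equation}
The right hand side is cubic in the difference $u^h-u$. To obtain a
coercive quantity we average over $h$ with respect to a probability
density,
\[
E(t)=\int_0^{N^{-2}}E_h(t)\,p(h)\,dh,\qquad p(h)=(1-s)N^{2-2s}h^{-s}.
\]

To estimate the difference we take a dyadic $\Lambda\ge N$ and use the
equation at frequencies up to $\Lambda$. This gives $u^h-u=\psi_1+\psi_2$,
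where
\begin{equation}\label{split}
\begin{split}
\psi_1(t)&=u_{>\Lambda}(t+h)-u_{>\Lambda}(t)
+i\int_0^h\Delta u_{\le\Lambda}(t+a)\,da,\\
\psi_2(t)&=-i\int_0^hP_{\le\Lambda}(|u|^2u)(t+a)\,da .
\end{split}
\end{equation}
By Lemma~\ref{ltime}(a) and Sobolev embedding, at all times in $I_0$
\[
\|u\|_{L^4}\lesssim K,\qquad
\|u_{\le\Lambda}\|_{L^6}\lesssim\Lambda c_\Lambda,\qquad
\|u_{>\Lambda}\|_{L^3}\lesssim\Lambda^{\frac12}c_\Lambda .
\]
We estimate $|u|^2u$ in $L^2$ on the set where
$|u_{\le\Lambda}|\ge|u_{>\Lambda}|$, and in $L^1$ on its complement.
Bernstein's inequality then shows that
$\|P_{\le\Lambda}(|u|^2u)\|_{L^2}\lesssim(\Lambda c_\Lambda)^3$. Hence for
$0\le t\le T$
\begin{equation}\label{psi2}
\|\psi_2(t)\|_{L^4}\lesssim\Lambda^{\frac74}c_\Lambda^3
\qquad\text{if }h\le\Lambda^{-2}.
\end{equation}

We first compare $E$ with the $H^s_N$ norm.

\begin{proposition}\label{pcoer}
There is a symbol $q(\xi)\approx\min\{\xi^2,N^{2-2s}\xi^{2s}\}$ such that
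for $0\le t\le T$
\[
E(t)=\langle q(\sqrt{-\Delta})u(t),u(t)\rangle+\frac12\|u(t)\|_{L^4}^4
+O\big(1+\|u(t)\|_{L^4}^3\big).
\]
\end{proposition}

\begin{proof}
By Duhamel's formula,
\begin{multline*}
E_h(t)=\frac1h\langle\sin(-h\Delta)u(t),u(t)\rangle\\
+\frac1h\int_0^h\Big(\Re\langle e^{i(a-h)\Delta}u(t),(|u|^2u)(t+a)\rangle
-\frac12\|u(t+a)\|_{L^4}^4\Big)da .
\end{multline*}
We claim that for $0\le a\le h$
\[
\|u(t+a)-u(t)\|_{L^4}+\|e^{i(a-h)\Delta}u(t)-u(t)\|_{L^4}\lesssim1 .
\]
For the first term use \eqref{split} with $\Lambda=N$ and with $a$ in place
of $h$. Then $\|\psi_1\|_{H^{3/4}}\lesssim KN^{-\frac14}\le1$, and
$\|\psi_2\|_{L^4}\lesssim K^3N^{-\frac54}\le1$ by \eqref{psi2}. The second
term is bounded in the same way as $\psi_1$. So the integrand above is
$\frac12\|u(t)\|_{L^4}^4+O(1+\|u(t)\|_{L^4}^3)$.

After averaging in $h$, the quadratic term has the symbol
\[
q(\xi)=(1-s)N^{2-2s}\xi^{2s}\,\Phi\Big(\frac{\xi^2}{N^2}\Big),\qquad
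\Phi(X)=\int_0^X\frac{\sin x}{x^{1+s}}\,dx .
\]
Since $x^{-1-s}$ is strictly decreasing, $\Phi$ is positive on
$(0,\infty)$ and has a positive limit at infinity. Near zero it is
comparable to $X^{1-s}$. This gives the stated size of $q$.
\end{proof}

Next we bound the variation of $E$.

\begin{proposition}\label{pinc}
For $0\le t\le T$ we have
\[
|E(t)-E(0)|\lesssim(1+T)K^5N^{-\frac12+7\e}.
\]
\end{proposition}

\begin{proof}
Given $h$, choose the dyadic $\Lambda\ge N$ with
$\frac14\Lambda^{-2}<h\le\Lambda^{-2}$. By \eqref{ident} and \eqref{split},
\[
|E_h(t)-E_h(0)|\lesssim\Lambda^2(R_1+R_2),\qquad
R_j=\int_0^T\!\!\int_M(|u|+|u^h|)\,|\psi_j|^3\,dx\,dt .
\]

{\bf The term $R_1$.} We apply Corollary~\ref{cst} to each dyadic piece of
$\psi_1$, using Minkowski's inequality for the integral in $a$. The piece
at frequency $\lambda$ comes with the factor
$\min\{1,\lambda^2\Lambda^{-2}\}$. After multiplication by this factor, the
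right hand sides of \eqref{L4} and \eqref{L2} increase geometrically for
$\lambda\le\Lambda$ and decrease geometrically for $\lambda\ge\Lambda$.
Hence on $[0,T]\times M$
\[
\begin{split}
\|\psi_1\|_{L^4}&\lesssim
(1+T)^{\frac14}K^{\frac12}\Lambda^{\frac14+3\e}c_\Lambda,\\
\|u\psi_1\|_{L^2}+\|u^h\psi_1\|_{L^2}&\lesssim
(1+T)^{\frac12}N^\e Kc_\Lambda .
\end{split}
\]
By H\"older's inequality,
\[
R_1\lesssim(1+T)K^2\Lambda^{\frac12+7\e}c_\Lambda^3 .
\]

{\bf The term $R_2$.} Since $s>\frac56$, we have
$\Lambda^{\frac56}c_\Lambda\le KN^{-\frac16}\le1$. Thus \eqref{psi2} gives
the smaller bound
\[
R_2\lesssim TK\Lambda^{\frac{21}4}c_\Lambda^9
\le TK\Lambda^{\frac14}c_\Lambda^3 .
\]

We insert $c_\Lambda=KN^{-1}(\Lambda/N)^{-s}$ and arrive at
\[
|E_h(t)-E_h(0)|\lesssim(1+T)K^5N^{-\frac12+7\e}
\Big(\frac\Lambda N\Big)^{\frac52-3s+7\e}.
\]
For small $\e$ the last exponent is negative. The bound is therefore
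uniform in $h$, and we can average it against $p$.
\end{proof}

We can now finish the proof of Proposition~\ref{pen}. The size of $q$ shows
that
\[
\|f\|_{H^s_N}^2\approx\langle q(\sqrt{-\Delta})f,f\rangle+\|f\|_{L^2}^2 .
\]
In Proposition~\ref{pcoer} the error term is absorbed by the positive
quartic term, up to a constant. Using the conservation of the $L^2$ norm we
get
\[
\|u(t)\|_{H^s_N}^2\lesssim E(t)+C+\|u_0\|_{L^2}^2,\qquad
E(0)\lesssim1+\|u_0\|_{H^s_N}^2+\|u_0\|_{L^4}^4 .
\]
Together with Proposition~\ref{pinc}, and after renaming $\e$, this is the
desired estimate.

\end{document}
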